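\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\def\FF{\mathcal F}\def\OO{\mathcal O}\def\VV{\mathcal V}\def\WW{\mathcal W}
\def\XF{\mathfrak X}\def\mf{\mathfrak m}\def\gf{\mathfrak g}\def\sfr{\mathfrak s}\def\kf{\mathfrak k}
\def\RB{\mathbb R}\def\CB{\mathbb C}\def\KB{\mathbb K}\def\bt{\mathbf t}
\def\Aut{\operatorname{Aut}}\def\GL{\operatorname{GL}}

\title{The Levi Decomposition of Singular Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the formal Levi decomposition of a singular foliation is realised by genuine vector fields. This holds for every semisimple subalgebra of the isotropy Lie algebra in the real analytic and holomorphic categories, and for every compact semisimple subalgebra in the smooth category. In particular, the analogues of Conn's linearisation theorems hold for singular foliations, with no underlying Lie algebroid assumed. Parallel transport of germs gives an action of a compact group up to negligible germs, and we show that every such action can be corrected to a true one. Finally, the same correction shows that the automorphism group of an arbitrary complex analytic singularity has a maximal reductive subgroup.
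\end{abstract}

\section{Introduction}

In this paper, we show that the semisimple part of a singular foliation can be put in linear normal form near any point. Given a semisimple subalgebra of the isotropy Lie algebra, of compact type if the foliation is only smooth, we lift it to a Lie algebra of vector fields that belong to the foliation and are linear in suitable coordinates. We first transport germs along paths in a compact group, which gives an action up to a controlled error. We then remove the error with the ordinary inverse function theorem.

Linearisation in the presence of a semisimple Lie algebra has a long history. For Lie algebra actions see Guillemin and Sternberg~\cite{GS}. Conn linearised analytic Poisson structures with semisimple isotropy~\cite{Conn1} and smooth ones with compact semisimple isotropy~\cite{Conn2}, and Crainic and Fernandes gave a geometric proof of the second result~\cite{CF}. Zung~\cite{Zung1} and Monnier and Zung~\cite{MZ} extended these theorems to Levi decompositions of Poisson structures and Lie algebroids, by fast convergence and Nash--Moser methods.

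For singular foliations the general theory has remained formal. Cerveau~\cite{Cerveau} proved a formal Levi theorem in 1979, together with linearisation theorems under genericity hypotheses on the linear part. Laurent-Gengoux and Ryvkin~\cite{LGR} extended the formal theorem to neighbourhoods of leaves. They take convergence as a hypothesis where they need it~\cite[Proposition~3.5 of the arXiv version]{LGR}. Linearisability is studied in~\cite{AZ,Zambon}, and the extension of Conn's theorem to singular foliations is among the open questions of~\cite{LGLR}. The Lie algebroid theorems do not apply, because a singular foliation is only a module of vector fields. On a minimal set of generators, the bracket cannot in general be chosen to satisfy the Jacobi identity~\cite{LGLS}. A smooth foliation also need not be a closed submodule, so a limit of its elements may leave it.

A related viewpoint is MacDonald's description of holonomy as parallel transport of germs~\cite{Mac}. There germs are allowed to vary smoothly, they are transported by the flows of time-dependent elements of the foliation (compare~\cite{GV}), and the resulting holonomy lies at the top of a tower
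\[
\text{germs}\longrightarrow\infty\text{-jets}\longrightarrow\cdots\longrightarrow 2\text{-jets}\longrightarrow 1\text{-jets}.
\]
The formal Levi theorem lifts a semisimple group from the bottom of this tower to the level of $\infty$-jets, one step at a time. We work directly at the top, transporting germs of coordinate systems where~\cite{Mac} transports germs of conserved sections. The paper is organised as follows.

Section~\ref{sec2} fixes notation and states the classical results that we use. Section~\ref{sec3} develops the transport of germs and introduces \textit{weak actions}. These are actions of a compact group modulo the flows that Androulidakis and Zambon factor out in their holonomy transformations~\cite{AZ}. The local computations in that section are versions with parameters of the bisubmersion calculus of Androulidakis and Skandalis~\cite{AS}.

Section~\ref{sec4} contains the central result, Theorem~\ref{rect}, which corrects every weak action to a true action. Averaging almost homomorphisms goes back to Grove, Karcher and Ruh~\cite{GKR}, and was applied to proper groupoids by Zung~\cite{Zung2}. Here there is no smooth groupoid in which to average. We follow instead a pattern familiar from Kuranishi's work~\cite{Kur}: we solve a modified equation, and then prove that the defect in the original equation is at most half its own size. We deduce the following.

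\begin{Theorem}[see Theorem~\ref{levi} and Corollary~\ref{conn}]
Let $\FF$ be a germ of smooth, real analytic or holomorphic singular foliation vanishing at the origin, and let $\sfr$ be a semisimple subalgebra of its isotropy Lie algebra~$\gf$. In the smooth case assume that $\sfr$ is of compact type. Then $\sfr$ lifts to a Lie subalgebra of~$\FF$ that consists of linear vector fields in suitable coordinates. If $\sfr=\gf$, then $\FF$ is linearisable.
\end{Theorem}

Section~\ref{sec4} ends with an application to singularity theory. Hauser and M\"uller~\cite{HM} proved that a singularity defined by \textit{algebraic} power series has a maximal reductive automorphism group; see also~\cite{Muller}. For logarithmic vector fields along a hypersurface, Granger and Schulze~\cite{GrS} obtained a formal lifting theorem, and convergence in the quasihomogeneous case. To our knowledge the case of an arbitrary analytic germ has remained open.

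\begin{Theorem}[see Theorem~\ref{aut}]
For every proper ideal $J\subset\CB\{x_1,\dots,x_n\}$, the group of biholomorphic germs preserving $J$ has a reductive subgroup that contains a conjugate of every other. A reductive linear group that preserves $J$ in some formal coordinates preserves it in some holomorphic coordinates.
\end{Theorem}

Section~\ref{sec5} discusses the questions that our results leave open.

\section{Background and prerequisites}\label{sec2}

\subsection{Notational conventions}

We work either in the smooth category, with $\KB=\RB$, or in the holomorphic category, with $\KB=\CB$. The word \textit{regular} means smooth or holomorphic accordingly. The real analytic case is treated by complexification in Section~\ref{seclevi}. Put $V=\KB^n$. Let $\OO$ be the ring of regular germs at $0\in V$, with maximal ideal $\mf$, and let $\XF$ be the module of germs of vector fields. A hat denotes completion, and $j^N$ denotes the $N$-jet at $0$. Time variables are real.

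The Lie algebra of a Lie group is that of its right-invariant vector fields, so that the generators of a left action form a homomorphism. Integrals over a compact group are taken with respect to the Haar probability measure.

\subsection{Singular foliations}

\begin{Definition}
A \textit{germ of singular foliation vanishing at the origin} is a finitely generated $\OO$-submodule $\FF\subset\mf\XF$ that is closed under Lie brackets. Its \textit{isotropy Lie algebra} is $\gf=\FF/\mf\FF$. We call $\FF$ \textit{linearisable} if it is generated by linear vector fields in some coordinates.
\end{Definition}

Near any point, a singular foliation is the product of a one-leaf foliation and a foliation of this kind, with the same isotropy Lie algebra~\cite{Cerveau,AS,LGLR}. Our results therefore apply at every point.

Fix $Y_1,\dots,Y_r\in\FF$ whose classes form a basis of $\gf$. They generate $\FF$ by Nakayama's lemma. We identify $\gf$ with $E=\KB^r$, and write
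\[
\rho_x\lambda=\sum_a\lambda_aY_a(x),\qquad\lambda\in E.
\]
For an $E$-valued germ $u$, the vector field $x\mapsto\rho_xu(x)$ is denoted $\rho(u)$. Its class in $\gf$ is $u(0)$. We write $\bt(\lambda,x)$ for the time-one flow of $\rho(\lambda)$ applied to $x$.

\subsection{Some classical results}

\begin{Theorem}[Artin~\cite{Artin}]\label{artin}
Let $F(x,y)$ be a vector of convergent complex power series. If $\hat y(x)$ is a formal solution of $F(x,y(x))=0$ with $\hat y(0)=0$, then for each $N$ there is a convergent solution with the same $N$-jet.
\end{Theorem}

\begin{Theorem}[Mostow~\cite{Mostow}]\label{mostow}
The unipotent radical of a complex linear algebraic group has a reductive complement, and every reductive subgroup is conjugate to a subgroup of any given complement.
\end{Theorem}

Reductive groups are not assumed connected. We use that a maximal compact subgroup of a complex reductive group is Zariski dense.

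We also use two facts about Banach spaces. First, let $Z$ be a compact manifold and let $F(z,y)$ be smooth, and regular in $y$. Then $y(\cdot)\mapsto F(\cdot,y(\cdot))$ is a regular map between open sets in spaces of $C^0$, or of $C^1$, functions on $Z$.

Second, let $P$ be a bounded idempotent operator. For $Q$ near $P$, the spectral projection
\[
\Pi(Q)=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-Q)^{-1}\,d\zeta
\]
is an idempotent that depends analytically on $Q$, and $\Pi(P)=P$. Let $Q'$ be near an idempotent $P'$ on a second space, and let $\varrho$ be a bounded operator from the first space to the second. Then
\begin{equation}\label{riesz}
\|\varrho\,\Pi(Q)-\Pi(Q')\varrho\|\le C\|\varrho Q-Q'\varrho\|,
\end{equation}
where $C$ depends only on $P$ and $P'$. This follows by integrating the identity
\[
\varrho(\zeta-Q)^{-1}-(\zeta-Q')^{-1}\varrho=(\zeta-Q')^{-1}(\varrho Q-Q'\varrho)(\zeta-Q)^{-1}.
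\]

\section{Germinal constructions}\label{sec3}

\subsection{Families of germs and their transport}

A \textit{family} over a manifold $Z$ is a germ along $Z\times\{0\}$ of a smooth map on $Z\times V$ that is regular in the second variable. It defines a plot of the diffeological space of germs of~\cite{Mac}. Identities between families are understood near $Z\times\{0\}$, and hence locally uniformly in the parameter, which we often omit.

\begin{Definition}
A family $f$ of diffeomorphism germs fixing $0$ is a family of \textit{symmetries} if there is a family $T$ of invertible matrices, called a \textit{transport matrix}, such that
\begin{equation}\label{sym}
Df(x)\,\rho_x=\rho_{f(x)}\,T(x).
\end{equation}
\end{Definition}

The matrix $T(0)$ is the automorphism of $\gf$ induced by $f_*$, so it is determined by $f$. Since \eqref{sym} is affine in $T$, partitions of unity show that the definition is local on $Z$. Families of symmetries are closed under composition and inversion.

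\begin{Lemma}\label{transport}
Let $u$ be a family of $E$-valued germs over $Z\times[0,1]$, and let $f_s$ be the flow of $\rho(u_s)$. Then $f$ is a family of symmetries. It has a transport matrix $T_s$ such that, for every coordinate $w$ on $Z$,
\begin{equation}\label{duhamel}
\partial_wf_s(x)=\rho_{f_s(x)}\,T_s(x)\int_0^sT_{s'}(x)^{-1}(\partial_wu_{s'})(f_{s'}(x))\,ds'.
\end{equation}
If $u_s(0)=0$ for all $s$, then $Df_s(0)=1$ and $T_s(0)=1$.
\end{Lemma}

\begin{proof}
The flow exists near $0$ because $0$ is fixed. Write $[Y_c,Y_a]=\sum_b\Gamma_{ca}^bY_b$. Then
\[
[\rho(u_s),Y_a]=\sum_b(B_s)_{ba}Y_b,\qquad (B_s)_{ba}=\sum_cu_{s,c}\Gamma_{ca}^b-Y_a(u_{s,b}).
\]
The matrix $M_s=Df_s(x)^{-1}\rho_{f_s(x)}$ satisfies $\partial_sM_s=M_sB_s(f_s(x))$ and $M_0=\rho_x$. Hence $M_s=\rho_xG_s$, where $G_s$ solves the same linear equation with $G_0=1$. Put $T_s=G_s^{-1}$. Formula~\eqref{duhamel} follows by integrating
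\[
\partial_s\big(Df_s^{-1}\partial_wf_s\big)=Df_s^{-1}\rho_{f_s}\,(\partial_wu_s)(f_s)=\rho_x\,T_s^{-1}(\partial_wu_s)(f_s).
\]
If $u_s(0)=0$, then $B_s(0)=0$ and $\rho(u_s)$ vanishes to second order at $0$.
\end{proof}

Taking $u=\lambda$ constant gives a regular matrix function $S$ with
\begin{equation}\label{S}
\partial_\lambda\bt(\lambda,x)=\rho_{\bt(\lambda,x)}S(\lambda,x),\qquad S(0,x)=1.
\end{equation}

\begin{Lemma}\label{local}
The following hold when all the arguments are near zero.
\begin{enumerate}
\item There is a constant $C$ such that
\begin{equation}\label{key}
|\bt(\lambda,y)-y-\rho_y\lambda|\le C\,|\lambda|\,|\bt(\lambda,y)-y|.
\end{equation}
\item Suppose that $\dot y(s)=\rho_{y(s)}u(s)$ for $s\in[0,1]$, and that $y(0)=\bt(\lambda_0,x)$. Then $y(s)=\bt(z(s),x)$, where $\dot z=S(z,x)^{-1}u(s)$ and $z(0)=\lambda_0$.
\item There is a regular map $\mu$ such that $\bt(\lambda,\bt(\lambda',x))=\bt(\mu(\lambda,\lambda',x),x)$, with $\mu(0,\lambda',x)=\lambda'$ and $\mu=\lambda+\lambda'+O(|\lambda|^2+|\lambda'|^2)$.
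\end{enumerate}
\end{Lemma}

\begin{proof}
The field $\rho(\lambda)$ has Lipschitz constant $O(|\lambda|)$. By Gronwall's inequality its trajectory from $y$ stays within $O(|\rho_y\lambda|)$ of $y$ for unit time. The left side of \eqref{key} is therefore $O(|\lambda||\rho_y\lambda|)$. For small $\lambda$ this gives $|\rho_y\lambda|\le2|\bt(\lambda,y)-y|$, and item~1 follows.

By \eqref{S}, the curve $\bt(z(s),x)$ solves the same initial value problem as $y(s)$, which proves item~2. Item~3 is the case $u=\lambda$, $\lambda_0=\lambda'$.
\end{proof}

Inequality \eqref{key} is a quantitative form of the period bounding lemma, which Debord applied to holonomy groupoids~\cite{Debord}. Its right side vanishes whenever the point does not move, even if $\lambda\neq0$. This is what will allow us to ignore the relations among the $Y_a$.

\subsection{Negligible families}

\begin{Definition}
A family $f$ over $Z$ is \textit{negligible} if, locally on $Z$, one has $f(x)=\bt(\nu(x),x)$ for a family $\nu$ with $\nu(0)=0$. We call $\nu$ a \textit{logarithm} of $f$.
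\end{Definition}

\begin{Lemma}\label{negl}\leavevmode
\begin{enumerate}
\item A family is negligible if and only if it is locally the time-one flow of some $\rho(u_s)$ with $u_s(0)=0$. In particular, the notion does not depend on the coordinates or on the generators.
\item A negligible family is a family of symmetries with $Df(0)=1$ and $T(0)=1$. Negligible families are closed under composition, inversion, and conjugation by families of symmetries.
\item A negligible family has a logarithm defined over all of $Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\nu$ is a logarithm, then $f_s(x)=\bt(s\nu(x),x)$ has $Df_s(0)=1$ and is the flow of $\rho(\nu\circ f_s^{-1})$. Conversely, if $f_s$ is the flow of $\rho(u_s)$ with $u_s(0)=0$, apply Lemma~\ref{local}(2) with $u(s)=u_s(f_s(x))$ and $\lambda_0=0$. This proves item~1.

The first claim of item~2 follows from Lemma~\ref{transport}. Compositions are handled by $\mu$, and the inverse of $f$ has logarithm $-\nu\circ f^{-1}$. Conjugation is handled by item~1, since a symmetry $\varphi$ with transport matrix $T$ carries $\rho(u)$ to $\rho((Tu)\circ\varphi^{-1})$.

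For item~3, take local logarithms $\nu_\alpha$ and a subordinate partition of unity $\chi_\alpha$. For small $\nu\in E$ put
\[
y=\bt(\nu,x),\qquad\kappa_\alpha=\mu(\nu_\alpha(x),-\nu,y),
\]
so that $f(x)=\bt(\kappa_\alpha,y)$. At $x=0$ we have $\kappa_\alpha=-\nu$. The implicit function theorem gives a unique family $\nu$ with $\nu(0)=0$ and $\sum\chi_\alpha\kappa_\alpha=0$. Apply \eqref{key} to each $\kappa_\alpha$ and sum with the weights $\chi_\alpha$. This gives
\[
|f(x)-y|\le C\max_\alpha|\kappa_\alpha|\,|f(x)-y|.
\]
Hence $f(x)=y$ for small $x$.
\end{proof}

\subsection{Weak actions}

Let $K$ be a compact Lie group, with identity element $e$.

\begin{Definition}
A \textit{weak action} of $K$ is a family $\phi$ of symmetries over $K$ such that the family $\phi(g)\phi(h)\phi(gh)^{-1}$ over $K\times K$ is negligible.
\end{Definition}

By Lemma~\ref{negl}(2), a weak action defines representations of $K$ on $V$ and on $E$, namely
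\[
A(g)=D\phi(g)(0),\qquad R(g)=T_{\phi(g)}(0).
\]
We give both spaces invariant norms.

\begin{Lemma}\label{glue}
Let $\phi_i$ be families of symmetries over the members $U_i$ of an open cover of $K$. Suppose that every family $\phi_i(g)\phi_j(h)\phi_l(gh)^{-1}$ is negligible where it is defined. Then there is a weak action $\phi$ such that each $\phi\,\phi_i^{-1}$ is negligible.
\end{Lemma}

\begin{proof}
Taking $g=h=e$, and then only $h=e$, shows that the families $\phi_i\phi_l^{-1}$ are negligible. Pass to a finite subcover, and suppose that $\phi$ has been constructed over $W=U_1\cup\dots\cup U_{i-1}$.

Over $W\cap U_i$ the family $\phi_i\phi^{-1}$ has a logarithm $\nu$, by Lemma~\ref{negl}(3). Let $(1-\chi,\chi)$ be a partition of unity on $W\cup U_i$ subordinate to $(W,U_i)$. The family
\[
x\mapsto\bt\big(\chi(g)\,\nu_g(\phi(g)x),\,\phi(g)x\big)
\]
extends by $\phi$ where $\chi=0$ and by $\phi_i$ where $\chi=1$. This completes the inductive step. The resulting family is a weak action by Lemma~\ref{negl}(2).
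\end{proof}

For a weak action and small $\lambda\in E$, put $\tau_{g,\lambda}(x)=\bt(\lambda,\phi(g)x)$. These maps form a family of symmetries. It has a transport matrix $T(g,\lambda,x)$ that is regular in $(\lambda,x)$, with $T(g,0,0)=R(g)$. The next lemma provides a multiplication for these maps. It is not associative in general.

\begin{Lemma}\label{product}
There is a smooth $E$-valued map $\VV(g,h,\lambda_1,\lambda_2,\lambda_3,x)$, defined for $g,h\in K$ and small $(\lambda,x)$, and regular in $(\lambda,x)$, such that
\[
\tau_{g,\lambda_1}\tau_{h,\lambda_2}(x)=\bt\big(\VV,\tau_{gh,\lambda_3}(x)\big),\qquad
\VV=\lambda_1+R(g)\lambda_2-\lambda_3+O(|x|+|\lambda|^2).
\]
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{local}(2) to the curve $s\mapsto\phi(g)\bt(s\lambda,y)$. By \eqref{sym} we obtain
\begin{equation}\label{theta}
\phi(g)\,\bt(\lambda,y)=\bt\big(\theta(g,\lambda,y),\phi(g)y\big),\qquad
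\theta=R(g)\lambda+O\big(|\lambda|(|\lambda|+|y|)\big).
\end{equation}
Let $\nu$ be a logarithm of $\phi(g)\phi(h)\phi(gh)^{-1}$ over $K\times K$. Starting from $\tau_{gh,\lambda_3}(x)$, we reach $\tau_{g,\lambda_1}\tau_{h,\lambda_2}(x)$ by applying $\bt$ successively with the parameters
\[
-\lambda_3,\qquad\nu_{g,h}(\phi(gh)x),\qquad\theta(g,\lambda_2,\phi(h)x),\qquad\lambda_1.
\]
Combine these four steps using $\mu$.
\end{proof}

\section{Rectification of weak actions and the Levi decomposition}\label{sec4}

\subsection{Existence}

\begin{Theorem}\label{rect}
Let $\phi$ be a weak action of a compact Lie group $K$. Then there is a regular germ $\Phi$, with $\Phi(0)=0$ and $D\Phi(0)=1$, such that the action $\psi(g)=\Phi A(g)\Phi^{-1}$ satisfies
\begin{equation}\label{concl}
\psi(g)x=\bt\big(\lambda(g,x),\phi(g)x\big).
\end{equation}
Here $x\mapsto\lambda(\cdot,x)$ is a regular map into $C^1(K,E)$ that vanishes at $0$. In particular, each germ $\psi(g)\phi(g)^{-1}$ is negligible.
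\end{Theorem}

\begin{proof}
We construct the orbits of $\psi$ one at a time. The unknowns are small elements
\[
\gamma\in C^1(K,V),\qquad\epsilon\in C^1(K\times K,E).
\]
Put $\tau^{g,h}=\tau_{gh^{-1},\epsilon(g,h)}$. Our aim is to make the \textit{defect}
\[
d(g,h)=\tau^{g,h}(\gamma(h))-\gamma(g)
\]
vanish.

\textit{Step 1: the modified equation.} Define
\begin{align*}
\nu(g,h,k)&=\VV\big(gh^{-1},hk^{-1},\epsilon(g,h),\epsilon(h,k),\epsilon(g,k),\gamma(k)\big),\\
m(g)&=\int\epsilon(g,h)\,dh.
\end{align*}
On $E$-valued and $V$-valued functions on $K$ respectively, define the operators
\begin{align*}
(Q_E\beta)(g)&=\int T\big(gh^{-1},\epsilon(g,h),\gamma(h)\big)\,\beta(h)\,dh,\\
(Q_Vb)(g)&=\int D\tau^{g,h}(\gamma(h))\,b(h)\,dh.
\end{align*}
They are bounded on both $C^0$ and $C^1$ functions. At $(\gamma,\epsilon)=0$ they reduce to the idempotents
\[
(P_E\beta)(g)=\int R(gh^{-1})\beta(h)\,dh,\qquad(P_Vb)(g)=\int A(gh^{-1})b(h)\,dh.
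\]
So $\Pi_E=\Pi(Q_E)$ and $\Pi_V=\Pi(Q_V)$ are defined, and their definitions on $C^0$ and on $C^1$ agree. For $v\in V$, consider the system
\begin{align}
\int A(g)^{-1}\tau^{g,h}(\gamma(h))\,dg&=v&&\text{for all }h\in K,\label{E1}\\
\int\nu(g,h,k)\,dk+\big((1-\Pi_E)m\big)(g)&=0&&\text{for all }g,h\in K.\label{E2}
\end{align}

The left sides define a regular map from a neighbourhood of zero in $C^1(K,V)\times C^1(K\times K,E)$ to the same space, and this map sends zero to zero. Its derivative at zero is triangular. Indeed, the linearisation of \eqref{E1} is $A(h)^{-1}\gamma(h)$. The linearisation of \eqref{E2} with respect to $\epsilon$ is
\[
F(g,h)=\epsilon(g,h)+R(gh^{-1})m(h)-(P_Em)(g).
\]
The map $\epsilon\mapsto F$ is invertible: one has $m(g)=\int F(g,h)\,dh$, and the displayed formula can then be solved for $\epsilon$.

By the inverse function theorem, for small $v$ the system has a unique small solution $(\gamma_v,\epsilon_v)$. It is regular in $v$ and of size $O(|v|)$, and $\gamma_v(h)=A(h)v+O(|v|^2)$.

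Right translation by $k\in K$ in all group variables preserves \eqref{E2}, and replaces $v$ by $A(k)v$ in \eqref{E1}. Uniqueness therefore gives
\begin{equation}\label{equiv}
\gamma_{A(k)v}(g)=\gamma_v(gk).
\end{equation}

\textit{Step 2: a cocycle relation for the defect.} Fix a small $v$ and omit it from the notation. From now on all norms are supremum norms. We write $\approx$ for equality up to $O(|v|\,\|d\|)$, with constants independent of $v$. Note that $\nu$, $m$ and $d$ are all $O(|v|)$.

Put
\[
y=\tau^{g,k}(\gamma(k))=\gamma(g)+d(g,k),\qquad y'=\tau^{g,h}\tau^{h,k}(\gamma(k))=\tau^{g,h}\big(\gamma(h)+d(h,k)\big).
\]
On a ball of radius $O(|v|)$ we have $D\tau^{g,h}=A(gh^{-1})+O(|v|)$. Hence
\[
y'-y\approx d(g,h)+A(gh^{-1})d(h,k)-d(g,k),
\]
and in particular $|y'-y|=O(\|d\|)$. By Lemma~\ref{product}, $y'=\bt(\nu(g,h,k),y)$. So \eqref{key} gives $y'-y\approx\rho_y\nu(g,h,k)$. As $|y-\gamma(g)|\le\|d\|$, we may replace $\rho_y$ by $\rho_{\gamma(g)}$. Thus
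\begin{equation}\label{cocycle}
\rho_{\gamma(g)}\nu(g,h,k)\approx d(g,h)+A(gh^{-1})d(h,k)-d(g,k).
\end{equation}

Define the operator $\varrho$ by $(\varrho\beta)(g)=\rho_{\gamma(g)}\beta(g)$, and put
\[
\beta=-(1-\Pi_E)m,\qquad c=\varrho\beta,\qquad b(g)=\int d(g,k)\,dk.
\]
Integrating \eqref{cocycle} over $k$ and using \eqref{E2}, we obtain
\begin{equation}\label{star}
c(g)\approx d(g,h)+A(gh^{-1})b(h)-b(g).
\end{equation}
In particular $\|c\|=O(\|d\|)$. Integrating \eqref{star} over $h$ gives $c\approx P_Vb$, and therefore $c\approx P_Vc$.

\textit{Step 3: the defect vanishes.} By \eqref{sym},
\[
(Q_V\varrho\beta')(g)=\int\rho_{\gamma(g)+d(g,h)}\,T\big(gh^{-1},\epsilon(g,h),\gamma(h)\big)\,\beta'(h)\,dh
\]
for every $\beta'$. Hence $\|\varrho Q_E-Q_V\varrho\|=O(\|d\|)$, and \eqref{riesz} gives $\|\varrho\Pi_E-\Pi_V\varrho\|=O(\|d\|)$. Since $\Pi_E\beta=0$ and $\|\beta\|=O(|v|)$, it follows that $\Pi_Vc\approx0$. Moreover $\Pi_V=P_V+O(|v|)$ and $\|c\|=O(\|d\|)$, so $P_Vc\approx0$. With Step~2 this yields
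\begin{equation}\label{cob}
c\approx0,\qquad P_Vb\approx0,\qquad d(g,h)\approx b(g)-A(gh^{-1})b(h).
\end{equation}

By \eqref{E1}, the vector $w=\int A(g)^{-1}d(g,h)\,dg$ is independent of $h$. By \eqref{cob},
\[
w\approx(P_Vb)(e)-A(h)^{-1}b(h)\approx-A(h)^{-1}b(h).
\]
So $b$ is approximately the function $h\mapsto-A(h)w$, which is fixed by $P_V$. Thus $b\approx P_Vb\approx0$, and \eqref{cob} gives $d\approx0$. This says that $\|d\|\le C|v|\,\|d\|$. Hence $d=0$ for all small $v$.

\textit{Step 4: conclusion.} Put $\Phi(v)=\gamma_v(e)$, so that $D\Phi(0)=1$. By \eqref{equiv} and the equation $d(g,e)=0$,
\[
\Phi(A(g)v)=\gamma_v(g)=\bt\big(\epsilon_v(g,e),\phi(g)\Phi(v)\big).
\]
This is \eqref{concl}, with $\lambda(g,x)=\epsilon_{\Phi^{-1}(x)}(g,e)$.
\end{proof}

The unknown functions in this proof are composed only with translations of $K$. This is why no derivatives are lost.

\subsection{Uniqueness}

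Suppose that a true action $\psi$ of $K$ is a family of symmetries. Then the formula
\begin{equation}\label{average}
\tilde\rho(\lambda)=\int\psi(g)_*\,\rho\big(R(g)^{-1}\lambda\big)\,dg
\end{equation}
defines an element of $\FF$, because \eqref{sym} lets us integrate its coefficients. Its class in $\gf$ is $\lambda$, and $\psi(g)_*\tilde\rho(\lambda)=\tilde\rho(R(g)\lambda)$. So $\FF$ has equivariant generators.

\begin{Theorem}\label{unique}
Let $\psi$ and $\psi'$ be actions of $K$ that are families of symmetries. If the family $\psi(g)\psi'(g)^{-1}$ is negligible, then $\psi$ and $\psi'$ are conjugate by a negligible germ.
\end{Theorem}

\begin{proof}
In the coordinates $\int A(g)^{-1}\psi(g)\,dg$ of Bochner, we have $\psi=A$. By \eqref{average} we may assume that $A(g)\rho_x=\rho_{A(g)x}R(g)$. As in Lemma~\ref{product}, formula \eqref{theta}, a logarithm of $\psi\psi'^{-1}$ and the map $\mu$ give a map $\WW(g,\lambda,\lambda',x)$ with
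\[
A(g)\,\bt(\lambda',x)=\bt\big(\WW,\bt(\lambda,\psi'(g)x)\big),\qquad
\WW=R(g)\lambda'-\lambda+O(|x|+|\lambda|^2+|\lambda'|^2).
\]
For small $x\in V$ and $\beta\in C^0(K,E)$, put
\[
y(g)=\bt(\beta(g),\psi'(g)x),\qquad\omega(g,h)=\WW\big(gh^{-1},\beta(g),\beta(h),\psi'(h)x\big).
\]
The equation $\int\omega(g,h)\,dh-(P_E\beta)(g)=0$ has linearisation $-\beta$ in $\beta$ at zero. It therefore has a unique small solution $\beta_x=O(|x|)$, which is regular in $x$. By uniqueness, $\beta_{\psi'(k)x}(g)=\beta_x(gk)$.

Let $\Delta(g,h)=A(gh^{-1})y(h)-y(g)$. Then $\|y-P_Vy\|\le\|\Delta\|\le2\|y-P_Vy\|$. Write $\approx$ for equality up to $O(|x|\,\|\Delta\|)$. Since $\Delta(g,h)=\bt(\omega(g,h),y(g))-y(g)$, inequality \eqref{key} gives $\Delta(g,h)\approx\rho_{y(g)}\omega(g,h)$. Integrating over $h$, we obtain
\[
(P_Vy-y)(g)\approx\rho_{y(g)}(P_E\beta)(g)\approx\rho_{(P_Vy)(g)}(P_E\beta)(g).
\]
The last function is fixed by $P_V$, by equivariance of $\rho$. Applying $1-P_V$ gives $P_Vy-y\approx0$. Hence $\Delta=0$ for small $x$. The negligible germ $f(x)=\bt(\beta_x(e),x)$ then satisfies $f(\psi'(g)x)=y(g)=A(g)f(x)$.
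\end{proof}

\subsection{The Levi decomposition}\label{seclevi}

\begin{Theorem}\label{levi}
Let $\FF$ be a germ of smooth, real analytic or holomorphic singular foliation vanishing at the origin, and let $\sfr\subset\gf$ be a semisimple subalgebra. In the smooth case assume that $\sfr$ is of compact type. Then there are a linear section $\sigma\colon\gf\to\FF$ of the projection, and coordinates in the same category, such that
\begin{enumerate}
\item $[\sigma(\xi),\sigma(\eta)]=\sigma([\xi,\eta])$ for all $\xi\in\sfr$ and $\eta\in\gf$;
\item $\sigma(\xi)$ is a linear vector field for all $\xi\in\sfr$.
\end{enumerate}
The vector fields $\sigma(\gf)$ generate $\FF$.
\end{Theorem}

\begin{proof}
We begin with the smooth and holomorphic cases. Let $\kf$ be $\sfr$ in the first case, and a compact real form of $\sfr$ in the second. The simply connected group $K$ with Lie algebra $\kf$ is compact.

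\textit{Step 1: transport along paths in $K$.} Consider smooth paths $g(s)$ in $K$ that start at $e$ and are constant near their endpoints. Put $\xi(s)=\partial_sg\,g^{-1}\in\kf\subset E$, and let $f_s$ be the flow of $X_s=\rho(\xi(s))$. We call $f_1$ the \textit{transport} along the path. Following a path $g(s)$ by a translated path $h(s)g(1)$ composes the transports.

Suppose that the path depends on a parameter $w$. By \eqref{duhamel}, the field $W_s=\partial_wf_s\circ f_s^{-1}$ equals $\rho(z_s)$ for a family $z$ with $z_0=0$. Equality of mixed partial derivatives gives $\partial_wX_s-\partial_sW_s=[X_s,W_s]$. Taking classes in $\gf$, we find
\[
\partial_w\xi-\partial_sz_s(0)=[\xi,z_s(0)].
\]
The curve $\partial_wg\,g^{-1}$ satisfies the same linear equation and also vanishes at $s=0$. Therefore $z_s(0)=\partial_wg\,g^{-1}$. If the endpoint $g(1)$ does not depend on $w$, then $z_1(0)=0$. By Lemma~\ref{negl}(1), a homotopy with fixed endpoints thus changes the transport by a negligible factor. The same holds for families of homotopies.

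Cover $K$ by small open sets $U_i$, and choose for each of them a smooth family of paths from $e$ to the points of $U_i$. Let $\phi_i$ be the corresponding transports. Near $e$ we use the paths along one-parameter subgroups, whose transports are the maps $\bt(\xi,\cdot)$. Since $K$ is simply connected, two families of paths with the same endpoints are, locally in the parameter, smoothly homotopic with fixed endpoints. So Lemma~\ref{glue} applies and gives a weak action $\phi$.

\textit{Step 2: the lift.} Let $\psi=\Phi A\Phi^{-1}$ be given by Theorem~\ref{rect}. Using \eqref{concl} and $\mu$, for small $\xi\in\kf$ we can write
\[
\psi(\exp\xi)x=\bt(\ell(\xi,x),x),\qquad\ell(\xi,0)=\xi.
\]
Here $\ell$ is a regular function of $x$ with values in $C^1$ functions of $\xi$. We have $\bt(\ell(0,x),x)=x$. So by \eqref{S}, the generator of $\psi$ associated to $\xi$ is
\[
\sigma(\xi)(x)=\rho_x\,S(\ell(0,x),x)\,\partial_\xi\ell(0,x)\,\xi.
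\]
It belongs to $\FF$ and has class $\xi$. The map $\sigma\colon\kf\to\FF$ is a homomorphism, and its values are linear in the coordinates $\Phi^{-1}$. In the holomorphic case we extend it complex linearly to $\sfr$.

Near any $g_0\in K$, the germ $\psi(\exp(\xi)g_0)$ is the time-one flow of $\sigma(\xi)$ composed with $\psi(g_0)$. Hence $\psi$ is a family of symmetries, and \eqref{average} gives an equivariant section $\tilde\rho$. Differentiating the equivariance shows that $[\sigma(\xi),\tilde\rho(\eta)]$ lies in the image of $\tilde\rho$. Taking classes shows that it equals $\tilde\rho([\xi,\eta])$. We complete the definition of $\sigma$ by setting $\sigma=\tilde\rho$ on an $\sfr$-invariant complement of $\sfr$ in $\gf$. The last claim of the theorem is Nakayama's lemma.

\textit{Step 3: the real analytic case.} Complexify $\FF$, keeping the $Y_a$ and the $\Gamma_{ca}^b$ real. Using a Cartan decomposition of $\sfr$, choose a compact form $\kf$ of $\sfr\otimes\CB$ that is stable under conjugation. Conjugation induces an involution $g\mapsto\bar g$ of $K$. Its fixed subgroup is connected, by \'E.~Cartan's theorem on involutions of simply connected compact groups. Call a family \textit{real} if $f_{\bar g}(\bar x)=\overline{f_g(x)}$, and similarly over $K\times K$. We check that every choice above can be made real.

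Take each $U_i$ stable under the involution. Near a fixed point $g_0$, use a path to $g_0$ inside the fixed subgroup, followed by the paths $\exp(s\xi)g_0$. Elsewhere let $U_i$ be a disjoint union $U\sqcup\bar U$, and use conjugate paths over the two pieces. Then the $\phi_i$ are real.

A real negligible family has a real logarithm. To see this, choose the local logarithms and the partition of unity in Lemma~\ref{negl}(3) to be permuted by conjugation, and use uniqueness in the implicit function theorem. A transport matrix of a real family is made real by averaging it with its conjugate. The maps $\bt$, $S$ and $\mu$ are real. Using invariant partitions of unity in Lemma~\ref{glue}, we conclude that $\phi$, $T$ and $\VV$ can be taken real.

Conjugation now carries the solution of \eqref{E1}--\eqref{E2} for $v$ to the solution for $\bar v$. Hence $\Phi$ is real, and $\sigma(\xi)$ is real for $\xi\in\sfr$. A real element of the complexified foliation lies in $\FF$, as one sees by taking real parts of its coefficients. Finally, we replace $\tilde\rho$ by its real part on a real invariant complement of $\sfr$.
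\end{proof}

Taking $\sfr=\gf$ gives the analogue of Conn's theorems.

\begin{Corollary}\label{conn}
Let $\FF$ be a germ of singular foliation vanishing at the origin. Suppose either that $\FF$ is real analytic or holomorphic and $\gf$ is semisimple, or that $\FF$ is smooth and $\gf$ is compact semisimple. Then in suitable coordinates $\FF$ is generated by a faithful linear representation of $\gf$.
\end{Corollary}

\begin{Example}
Compactness cannot simply be omitted in the smooth case. Guillemin and Sternberg~\cite{GS} construct a smooth action of $\mathfrak{sl}_2(\RB)$ on $\RB^3$ whose linear part is the adjoint representation, and which has three-dimensional orbits arbitrarily near the origin. The foliation that it generates has isotropy Lie algebra $\mathfrak{sl}_2(\RB)$. It is not linearisable, because adjoint orbits have dimension at most two.
\end{Example}

\subsection{Automorphisms of analytic singularities}

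Let $J\subset\OO=\CB\{x_1,\dots,x_n\}$ be a proper ideal, not necessarily reduced. Let $\Aut(J)$ be the group of biholomorphic germs that fix $0$ and preserve $J$. A group of germs is called \textit{reductive} if in some holomorphic coordinates it is a reductive algebraic subgroup of $\GL_n(\CB)$.

\begin{Theorem}\label{aut}\leavevmode
\begin{enumerate}
\item If a reductive subgroup of $\GL_n(\CB)$ preserves $\hat J$ after a formal change of coordinates, then it preserves $J$ after a holomorphic change of coordinates.
\item The group $\Aut(J)$ has a reductive subgroup $G$ such that every reductive subgroup of $\Aut(J)$ is conjugate, within $\Aut(J)$, to a subgroup of $G$.
\end{enumerate}
\end{Theorem}

For instance, an ideal that is formally homogeneous for integer weights of arbitrary signs is homogeneous for the same weights in holomorphic coordinates. We prove the theorem by means of the singular foliation
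\[
\FF=\{Y\in\mf\XF:\ Y(J)\subset J\},
\]
which is finitely generated because $\OO$ is Noetherian. Flows of time-dependent elements of $\FF$ preserve $J$, since generators of $J$ satisfy a linear differential equation along them. Thus negligible germs belong to $\Aut(J)$. By flatness, $\hat\FF$ consists of all formal fields that vanish at $0$ and preserve $\hat J$. By the Artin--Rees lemma we can fix $N\ge1$ with
\begin{equation}\label{AR}
\hat\FF\cap\hat\mf^{N+1}\hat\XF\subset\hat\mf\hat\FF.
\end{equation}
The following lemma passes from the $N$-th level of the tower of jets to the level of germs.

\begin{Lemma}\label{jets}
Let $f_p\in\Aut(J)$ be a family that is real analytic in $(p,x)$. If $j^Nf_p$ is the identity for all $p$, then $f$ is negligible.
\end{Lemma}

\begin{proof}
We work near $p=0$. The series $\log f_p^*=\sum_{j\ge1}(-1)^{j+1}(f_p^*-1)^j/j$ defines a formal vector field whose time-one flow is $f_p$. It preserves $\hat J$ and has zero $N$-jet, so it lies in $\hat\mf\hat\FF$ by \eqref{AR}. Its Taylor coefficients are analytic in $p$.

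The surjection $\rho\colon\hat\mf\otimes E\to\hat\mf\hat\FF$ has a continuous linear right inverse, as does every continuous linear surjection of linearly compact vector spaces. Hence $\log f_p^*=\rho(u_p)$, where $u_p(0)=0$ and each Taylor coefficient of $u_p$ is analytic in $p$.

Now solve the differential equation in the proof of Lemma~\ref{negl}(1) order by order in $x$. This gives $\hat\nu_1,\dots,\hat\nu_n\in\CB[[p,x]]\otimes E$ with
\[
\bt\Big(\sum_ix_i\hat\nu_i,\,x\Big)=f_p(x).
\]
After subtracting the constant terms of the $\hat\nu_i$, this is a convergent system to which Theorem~\ref{artin} applies, in the variables $(p,x)$. A convergent solution gives a logarithm $\sum_ix_i\nu_i$ of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{aut}]
We first describe the jets of $\Aut(J)$. In the algebraic group of $l$-jets of diffeomorphisms, let $B_l$ be the stabiliser of $(J+\mf^{l+1})/\mf^{l+1}$. For fixed $j$, the images of the $B_l$ in $B_j$ form a decreasing chain of algebraic subgroups, which stabilises at some $L_j$. The maps $L_{j+1}\to L_j$ are surjective, and the inverse limit is the group of formal automorphisms of $\hat J$. These maps are also surjective on Lie algebras, so the Lie algebra of $L_N$ is contained in $j^N\hat\FF=j^N\FF$.

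Every element of $L_N$ is the jet of an element of $\Aut(J)$. Indeed, let $a_i$ generate $J$, and apply Theorem~\ref{artin} to the equations $a_i\circ\varphi=\sum_jb_{ij}a_j$ in the unknowns $\varphi$ and $b_{ij}$. The resulting inclusion $\varphi^*J\subset J$ is an equality because $\OO$ is Noetherian.

Let $H\subset L_N$ be a reductive subgroup, and let $K\subset H$ be a maximal compact subgroup. Choose a real linear map $\ell$ from the Lie algebra of $K$ to $\FF$ with $j^N\ell(\xi)=\xi$. For $g_i\in K$, choose $\varphi_i\in\Aut(J)$ with $j^N\varphi_i=g_i$. Near $g_i$ put
\begin{equation}\label{locsec}
\phi_i(\exp(\xi)g_i)=\exp(\ell(\xi))\circ\varphi_i.
\end{equation}
These are real analytic families of symmetries of $\FF$. They lie in $\Aut(J)$ and satisfy $j^N\phi_i(g)=g$. By Lemma~\ref{jets} they satisfy the hypothesis of Lemma~\ref{glue}, so we obtain a weak action with $A(g)=j^1g$.

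Theorem~\ref{rect} now gives $\Phi$ such that $\Phi\circ j^1g\circ\Phi^{-1}\in\Aut(J)$ for all $g\in K$. Preserving the ideal $\Phi^*J$ modulo any power of $\mf$ is a Zariski closed condition on a linear map. By Zariski density and Krull's intersection theorem, the same inclusion therefore holds for all $g\in H$. A formal action as in item~1 defines a reductive subgroup $H\subset L_N$, and $j^1H$ is linearly conjugate to the given group. This proves item~1.

For item~2, let $H$ be a reductive complement to the unipotent radical of $L_N$, and put $G=\Phi\,(j^1H)\,\Phi^{-1}$. The kernel of $L_N\to L_1$ is unipotent, so $j^NG$ is again such a complement. Let $G'\subset\Aut(J)$ be reductive. By Theorem~\ref{mostow}, after conjugating $G'$ by an element of $\Aut(J)$ we may assume that $j^NG'\subset j^NG$.

The map $j^N$ is injective on $G$ and on $G'$. So a maximal compact subgroup $K'$ of $G'$ has two real analytic actions with the same $N$-jets, one through $G'$ and one through $G$. By Lemma~\ref{jets}, they differ from each other, and locally from families of the form \eqref{locsec}, by negligible factors. In particular both are families of symmetries. By Theorem~\ref{unique} they are conjugate by a negligible germ, which lies in $\Aut(J)$. By Zariski density at each finite jet order, this germ conjugates all of $G'$ into $G$.
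\end{proof}

\section{Outlook}\label{sec5}

We close with three questions that our results do not settle.

Firstly, Theorem~\ref{levi} is local at a point, whereas the formal theorem of~\cite{LGR} and the formal classification of~\cite{FLG} concern neighbourhoods of whole leaves. It is natural to try to replace $K$ in Theorem~\ref{rect} by a transitive Lie groupoid over the leaf with compact isotropy groups.

Secondly, in the smooth category we lift only subalgebras of compact type. We do not know for which noncompact semisimple Lie algebras Corollary~\ref{conn} remains true. Nor do we know whether a Levi factor always lifts to a Lie subalgebra of a smooth foliation when the lift is not required to be linearisable.

Finally, our proof establishes identities between maps of $V$, and ignores the kernel of $\rho$. It therefore does not by itself recover the normal forms of~\cite{Zung1,MZ}, which concern the bracket of a Lie algebroid. It would be interesting to know whether the same method gives a Levi decomposition of the universal Lie $\infty$-algebroid of~\cite{LGLS}.

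\end{document}
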